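\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Conf}{\mathsf{Conf}}
\newcommand{\hl}{\hat\lambda}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Pk}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Isomorphisms between invariant determinantal point processes and Poisson point processes without amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every nonzero invariant determinantal point process with Hermitian kernel on a nondiscrete, noncompact, locally compact second countable group is isomorphic to a Poisson point process. The group need not be amenable or unimodular, and the kernel need not be invariant. The result also holds for isometric actions on Riemannian manifolds, and thus for the Ginibre process and the zeros of the hyperbolic Gaussian analytic function. The case of translation-invariant kernels on $\R^d$ is due to Osada. We also show that, even in that case, the isomorphism cannot always be finitary.
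\end{abstract}

\section{Introduction and the main results}\label{s:1}

We study the isomorphism problem for point processes that are invariant under a locally compact group. Osada \cite{Osa} proved that a determinantal point process on $\R^d$ with a translation-invariant kernel is isomorphic to a Poisson point process, although its particles repel each other and Poisson particles do not interact.

Two basic determinantal point processes lie outside that theorem. The Ginibre process has a translation-invariant law, but its kernel is not translation-invariant. The zeros of the power series with independent standard complex Gaussian coefficients form a determinantal point process that is invariant under the isometries of the hyperbolic plane \cite{PV}, and this group is not amenable. We prove an isomorphism theorem that covers both.

We first fix the terminology. A $G$-action system is a standard probability space with a measure-preserving action of a group $G$. A factor map is a measure-preserving map $\phi$ between two such systems with $\phi(g\omega)=g\phi(\omega)$ a.s.\ for each $g\in G$. An isomorphism is a factor map that is bijective modulo null sets. We often denote a system by the random object that generates it.

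Let $E$ be a locally compact second countable Hausdorff space, and let $\Conf(E)$ be the space of integer-valued Radon measures on $E$. We write $\pi_\lambda$ for the Poisson point process with intensity measure $\lambda$. Let $\lambda_0$ be a Radon measure on $E$, and let $K$ be a Hermitian, locally trace class operator on $L^2(E,\lambda_0)$ with $0\le K\le I$. There is a unique point process $\mu$ whose correlation functions with respect to $\lambda_0$ are $\det[K(x_a,x_b)]_{a,b=1}^j$ \cite{Sos,ST1}. In this paper, a \emph{determinantal point process} means a process of this form. Its intensity measure is $\lambda(dx)=K(x,x)\lambda_0(dx)$. Invariance always refers to the law $\mu$, not to $K$.

Our main theorem is the following.

\begin{thm}\label{t:main}
Let $G$ be a noncompact, locally compact second countable group acting continuously and properly on $E$. Let $\mu$ be a $G$-invariant determinantal point process whose intensity measure $\lambda$ is nonzero and nonatomic. Assume that
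\begin{equation}\label{:free}
\text{for some $k\in\N$, $\lambda^k$-a.e.\ point of $E^k$ has trivial stabilizer.}
\end{equation}
Then $(\Conf(E),\mu,G)$ is isomorphic to $(\Conf(E),\pi_{r\lambda},G)$ for every $r>0$.
\end{thm}

\begin{cor}\label{c:main}
Let $\mu$ be a $G$-invariant determinantal point process on $E$ with $\lambda\ne0$. Then $\mu$ is isomorphic to $\pi_\lambda$ in each of the following cases.

\noindent{\rm(1)} $E=G$ is a nondiscrete, noncompact, locally compact second countable group acting by left translations.

\noindent{\rm(2)} $E$ is a connected complete Riemannian manifold, $G$ is a noncompact closed group of isometries, and $\lambda$ is absolutely continuous with respect to the volume.
\end{cor}

Part (1) with $G=\R^d$ contains the theorem of \cite{Osa}. Part (2) applies to the two examples above with their full isometry groups.

We remark that \eqref{:free} cannot simply be dropped. Let $(\Z/2)^{\Z}\rtimes\Z$ act on $\Z\times\Z/2\times[0,1]$, and place one uniform point in each interval independently. This process is determinantal. The element that exchanges the two intervals over $0$ fixes its sample with probability zero, but fixes a Poisson sample with positive probability.

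The main step toward Theorem~\ref{t:main} needs no assumption on the group. Let $X$ have law $\mu$, and let $X^\sharp$ be $X$ with independent uniform marks in $[0,1]$. Let $N$ and $\Pi$ be Poisson point processes on $E\times\R_+$ with intensity $\lambda\otimes\mathrm{Leb}$, with $\Pi$ independent of $X^\sharp$. We call the $E$-coordinate of a marked point its location. Groups act on locations only.

\begin{thm}\label{t:split}
Let $\mu$ be a determinantal point process with nonatomic $\lambda$, and let $G$ be any group of homeomorphisms of $E$ preserving $\mu$. Then there is an isomorphism from $N$ to $(X^\sharp,\Pi)$ under which the set of locations of $N$ is the disjoint union of $X$ and the set of locations of $\Pi$.
\end{thm}

If $\lambda$ has atoms, Theorem~\ref{t:split} applies to $X^\sharp$, which is determinantal on $E\times[0,1]$. Hence every determinantal point process is a factor of a Poisson point process, equivariantly under all its symmetries.

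Poisson point processes on $\R^d$ are finitarily isomorphic to each other \cite{SW}. Our last result shows that Theorem~\ref{t:main} has no such strengthening. The definition of a finitary factor is recalled in Section~\ref{s:7}.

\begin{thm}\label{t:fin}
Let $A\subset[0,1]$ be a compact set of irrational numbers with positive Lebesgue measure. The determinantal point process on $\R^d$ with kernel
\[
K(x,y)=\int_{A\times[0,1]^{d-1}}e^{2\pi i(x-y)\cdot t}\,dt
\]
is not a finitary factor of any homogeneous marked Poisson point process.
\end{thm}

On $\Z^d$, the Bernoulli property of determinantal processes with invariant kernels is due to Lyons and Steif \cite{LS} and to Shirai and Takahashi \cite{ST2}. Lyons and Thom \cite{LT} extended it to amenable Cayley graphs and asked whether, in general, such processes are factors of Bernoulli shifts. This was recently proved for every countable group acting on itself \cite{OAI}. That result concerns discrete spaces and gives a factor map, not an isomorphism. For Poisson point processes themselves, isomorphisms over nonamenable groups were constructed by Wilkens \cite{Wil}. We do not decide whether a determinantal process on a countable nonamenable group, where $\lambda$ is atomic, is isomorphic to a Bernoulli shift.

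The proof in \cite{Osa} rests on the theory of Ornstein and Weiss \cite{OW}, in particular on the fact that factors of Bernoulli shifts are Bernoulli. This fact fails for some nonamenable groups \cite{Pop}, so we construct the isomorphism directly, in three steps. First, we hide $X$ among the atoms of a gamma random measure. We show that the result is the image of the gamma random measure under an explicit invertible flow, which changes only the masses. Second, we observe through Brownian noise which atoms belong to $X$. This step adapts the argument of \cite{OAI}, which builds on stochastic localization \cite{Eld} and on \cite{NSZ}. These two steps give Theorem~\ref{t:split}. Third, we remove the auxiliary randomness by storing it in small displacements of some particles of $X$. To our knowledge, the first and third steps are new. They draw on the multiplicative quasi-invariance of the gamma process \cite{TVY} and on the extraction of randomness from the positions of particles in \cite{HLS,SW}.

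The paper is organized as follows. Section~\ref{s:2} contains general lemmas. In Section~\ref{s:3}, we define the flow from the determinantal kernel. In Section~\ref{s:4}, we identify the image of the gamma random measure. We prove Theorem~\ref{t:split} in Section~\ref{s:5}, Theorem~\ref{t:main} and Corollary~\ref{c:main} in Section~\ref{s:6}, and Theorem~\ref{t:fin} in Section~\ref{s:7}.

\section{Notions related to isomorphisms}\label{s:2}

This section gathers the tools that do not involve determinants.

We use the marking theorem and the multivariate Mecke formula for Poisson point processes \cite{LP}. By the latter, if a subset of $E^j$ is $\lambda^j$-null, then a.s.\ no $j$-tuple of distinct points of $N$ has its locations in that subset. In particular, the locations are distinct when $\lambda$ is nonatomic. We also use that an injective Borel map between standard Borel spaces has a Borel image and a Borel inverse.

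Let $V$ be a random element of a standard Borel space whose law $P_y$ is nonatomic and depends measurably on a parameter $y$. Fix a Borel injection $\iota$ of this space into $\R$. Then $\omega=P_y\{v:\iota(v)\le\iota(V)\}$ is uniform on $[0,1]$, and $V$ is a.s.\ a Borel function of $(y,\omega)$. We call $\omega$ the \emph{quantile transform} of $V$.

The next lemma is a measure-theoretic form of Elliott's approximate intertwining; see \cite[Section~2.3]{Ror}. An automorphism is an isomorphism of a system onto itself.

\begin{lem}\label{l:int}
Let $(\Omega,\mathcal F,\PP)$ be a $G$-action system and $\mathcal A\subset\mathcal F$ an invariant $\sigma$-field. Suppose that for all finite sets $F\subset L^2(\mathcal A)$, $F'\subset L^2(\mathcal F)$ and all $\epsilon>0$, there is an automorphism $\alpha$ such that $Uf=f\circ\alpha$ satisfies
\[
\|Uf-f\|<\epsilon\quad(f\in F),\qquad \operatorname{dist}\bigl(f',UL^2(\mathcal A)\bigr)<\epsilon\quad(f'\in F').
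\]
Then the system is isomorphic to its $\mathcal A$-factor.
\end{lem}

\begin{proof}
Let $(f_j)$ and $(f_j')$ be dense in $L^2(\mathcal A)$ and $L^2(\mathcal F)$. Put $V_0=I$. Inductively choose an operator $U_n$ as above and $f_{n,j}\in L^2(\mathcal A)$, $j\le n$, such that
\[
\|U_nf_{n,j}-V_{n-1}^{-1}f'_j\|<2^{-n},\qquad \|U_nf-f\|<2^{-n},
\]
where $f$ ranges over $f_1,\dots,f_n$ and the $f_{m,j}$ with $m<n$. Put $V_n=V_{n-1}U_n$. Since $\|V_nf-V_{n-1}f\|=\|U_nf-f\|$, the $V_n$ converge strongly on $L^2(\mathcal A)$ to an isometry $V$. We have $\|Vf_{n,j}-f'_j\|\le2^{1-n}$, so $V$ is onto. As a strong limit of the $V_n$, it sends indicators to indicators, preserves Boolean operations, and commutes with $G$. An equivariant isomorphism of the measure algebras of standard probability spaces is induced by an isomorphism of the systems.
\end{proof}

Let $J$ be countable. We call $b:[0,T]\times\ell^\infty(J)\to\ell^\infty(J)$ a \emph{$C$-field} if each $b_i$ is Borel in $t$, $|b_i|\le C$, and $|b_i(t,\theta)-b_i(t,\theta')|\le C\|\theta-\theta'\|_\infty$.

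\begin{lem}\label{l:ode}
For a $C$-field $b$, the equation $\theta_i(t)=\int_0^tb_i(s,\theta(s))\,ds$, $i\in J$, has a unique solution. Suppose that $b^k$ are $C$-fields and that $b^k_i(t,\theta^k)\to b_i(t,\theta)$ for all $i,t$ whenever $\theta^k\to\theta$ boundedly and coordinatewise. Then the corresponding solutions converge coordinatewise.
\end{lem}

\begin{proof}
The Picard iterates starting from $0$ converge uniformly to a solution, and the $j$th iterate is within $(CT)^{j+1}/(j+1)!$ of every solution. This bound does not depend on $k$. For fixed $j$, the $j$th iterates for $b^k$ converge coordinatewise to that for $b$, by induction and dominated convergence.
\end{proof}

\section{The flow associated with the determinantal kernel}\label{s:3}

In Sections~\ref{s:3}--\ref{s:5}, $\mu$ and $G$ are as in Theorem~\ref{t:split}. Our aim here is to define a flow on atomic measures.

We begin with a normalization. For compact $\Lambda$, the operator $1_\Lambda K^{1/2}$ is Hilbert--Schmidt. Hence $(K^{1/2}f)(x)=\ip{f}{v_x}$ for a Borel family of vectors $v_x\in H:=L^2(E,\lambda_0)$, and $K(x,y)=\ip{v_y}{v_x}$. Put $u_x=v_x/\|v_x\|$, taking any unit vector on the $\lambda$-null set where $v_x=0$. The correlation functions of $\mu$ with respect to $\lambda$ are then
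\[
\rho_j(x_1,\dots,x_j)=\det[\ip{u_{x_a}}{u_{x_b}}]_{a,b=1}^j,
\]
and $K\le I$ gives
\begin{equation}\label{:bessel}
\int_E|\ip{f}{u_x}|^2\,\lambda(dx)\le\|f\|^2\qquad(f\in H).
\end{equation}

Let $\hat E=E\times\N$ and $\hl=\lambda\otimes\sum_{l\ge1}2^{-l}\delta_l$. We call $E\times\{l\}$ the $l$th layer and put $u_{(x,l)}=u_x$. Let $\hat X$ be obtained by sending each point of $X$ independently to the $l$th layer with probability $2^{-l}$. Its correlation functions with respect to $\hl$ are again the Gram determinants $\rho_j$.

Write $[n]=\{1,\dots,n\}$. A \emph{window} is a set $D=\Lambda\times[n]$ with $\Lambda$ compact. Let $P_zf=\ip{f}{u_z}u_z$. For a finite signed measure $\eta$ on a window, the operator $T(\eta)=\int P_z\,\eta(dz)$ is of trace class, and the Fredholm expansion reads
\begin{equation}\label{:fred}
\det(I+T(\eta))=\sum_{j\ge0}\frac1{j!}\int\rho_j\,d\eta^{\otimes j}.
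\end{equation}

Let $\MM$ be the set of purely atomic measures $h=\sum_im_i\delta_{z_i}$ on $\hat E$ that are finite on windows. For a bounded sequence $\theta$, put $e^\theta h=\sum_ie^{\theta_i}m_i\delta_{z_i}$. We switch on the layers one after another by the functions
\[
a_t(x,l)=\min\{1,\max\{0,t-l+1\}\},\qquad t\ge0.
\]
For $t\le n$ and $D=\Lambda\times[n]$, where $\Lambda$ is compact or equal to $E$, define
\begin{align*}
q_t^D(f;h)&=\Bigl(\|f\|^2-\int_Da_t|\ip{f}{u_z}|^2d\hl\Bigr)+\int_Da_t|\ip{f}{u_z}|^2dh,\\
\kappa_t^D(z;h)&=\sup_{f\in H}\bigl\{2\operatorname{Re}\ip{f}{u_z}-q_t^D(f;h)\bigr\}.
\end{align*}
By \eqref{:bessel}, the term in parentheses is at least $2^{-n}\|f\|^2$. The second term may be infinite when $\Lambda=E$. In that case $\kappa^D_t$ does not depend on $n\ge t$, and we write $\kappa_t$. For a window,
\begin{equation}\label{:res}
\kappa_t^D(z;h)=\bigl\langle\bigl(I+T(a_t(h-\hl)|_D)\bigr)^{-1}u_z,u_z\bigr\rangle.
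\end{equation}

\begin{lem}\label{l:kappa}
Let $t\le n$ and $h\in\MM$.

\noindent{\rm(1)} $0\le\kappa^D_t\le2^n$, and $m_i\kappa_n^D(z_i;h)\le1$ for $z_i\in D$.

\noindent{\rm(2)} If $\|\theta\|_\infty\le\epsilon$, then
$e^{-\epsilon}\kappa_t^D(z;h)\le\kappa_t^D(z;e^\theta h)\le e^{\epsilon}\kappa_t^D(z;h)$.

\noindent{\rm(3)} Let $D_k=\Lambda_k\times[n]$ be windows with $\Lambda_k\uparrow E$, and let $\theta^k\to\theta$ boundedly and coordinatewise. Then $\kappa_t^{D_k}(z;e^{\theta^k}h)\to\kappa_t(z;e^\theta h)$.
\end{lem}

\begin{proof}
The bounds $q_t^D(f;h)\ge2^{-n}\|f\|^2$ and $q_n^D(f;h)\ge m_i|\ip{f}{u_{z_i}}|^2$ give (1).

Both terms of $q^D_t$ are nonnegative, so replacing $h$ by $e^\theta h$ changes $q_t^D$ by a factor in $[e^{-\epsilon},e^\epsilon]$. Multiplying a quadratic form by $c>0$ divides the supremum by $c$. This gives (2).

For (3), write $q_k$ and $q$ for the forms involved. If $q(f)<\infty$, then $q_k(f)\to q(f)$ by dominated convergence. This gives the required bound on the lower limit. For the upper limit, let $f_k$ be the maximizer for $q_k$. By \eqref{:res}, $\|f_k\|\le2^n$. Pass to a subsequence realizing the upper limit along which $f_k\to f$ weakly. The first term of $q_k$ dominates the first term of $q$, which is a bounded nonnegative form and hence weakly lower semicontinuous. Fatou's lemma applies to the second term. Thus $q(f)\le\liminf q_k(f_k)$, and the claim follows.
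\end{proof}

By (3), $\kappa_t(z;h)$ is jointly Borel. For $h=\sum_i m_i\delta_{z_i}\in\MM$, consider the equation
\begin{equation}\label{:flow}
h_t=e^{\theta(t)}h,\qquad \theta_i(t)=\int_0^t\dot a_s(z_i)\,\kappa_s(z_i;h_s)\,ds .
\end{equation}
By (1) and (2), its right-hand side is a $2^n$-field on $[0,n]$, so Lemma~\ref{l:ode} gives a unique solution. Each layer moves only during one unit of time. Hence we can define $\Phi(h)=h_\infty\in\MM$. For a window $D=\Lambda\times[n]$, we define $\Phi^D(h)$ in the same way, starting from $h|_D$, using $\kappa^D$, and stopping at time $n$.

Let $Q$ be the law on $\MM$ of the gamma random measure $\sum_im_i\delta_{z_i}$. Here $\{(z_i,m_i)\}$ is a Poisson point process with intensity $\hl(dz)\,m^{-1}e^{-m}dm$.

\begin{lem}\label{l:phi}
$\Phi$ is a Borel bijection of $\MM$ that preserves the positions of the atoms. For each $g\in G$, $\Phi(gh)=g\Phi(h)$ for $Q$-a.e.\ $h$.
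\end{lem}

\begin{proof}
Measurability follows from the Picard iteration. During $[l-1,l]$, only the $l$th layer moves, and its velocity depends only on the first $l$ layers. Given the earlier layers, this motion is a bijection, because Lemma~\ref{l:ode} also applies backward in time. By induction on $l$, $\Phi$ is bijective.

Since $g$ preserves $\mu$, it preserves $\hl$, and $\rho_j\circ g=\rho_j$ a.e. By Fubini's theorem and the Mecke formula, $Q$-a.e.\ $h$ has the following property: for all distinct atoms $z_1,\dots,z_l$ of $h$ and all $j\ge l$,
\[
\rho_j(gz_1,\dots,gz_l,gy)=\rho_j(z_1,\dots,z_l,y)\quad\text{for $\hl^{j-l}$-a.e.\ }y.
\]
Moreover, $\rho_j$ vanishes when two arguments coincide. Let $h'\in\MM$ have the same atoms as $h$. By \eqref{:fred}, $\det(I+T(a_t(h'-\hl)|_D))$ is unchanged when $(h',D)$ is replaced by $(gh',gD)$. Its logarithmic derivative in the mass at $z_i\in D$ is $a_t(z_i)\kappa_t^D(z_i;h')$. Letting $\Lambda\uparrow E$, we obtain $\kappa_t(gz_i;gh')=\kappa_t(z_i;h')$ whenever $a_t(z_i)>0$. The uniqueness for \eqref{:flow} completes the proof.
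\end{proof}

\section{Gamma representations of determinantal point processes}\label{s:4}

In this section, we compute the image of $Q$ under $\Phi$. Let $h$ have law $Q$ and be independent of $\hat X$. Let $e_z$ be independent exponential variables with mean $1$. We call
\[
h^*=h+\sum_{z\in\hat X}e_z\delta_z
\]
the \emph{gamma representation} of $\mu$, and denote its law by $Q^*$. We write $Q_D$ and $Q_D^*$ for the laws of the restrictions to $D$.

Fix a window $D=\Lambda\times[n]$ and put $S=T(\hl|_D)\le(1-2^{-n})I$. For a finite set $A\subset D$, let
\[
J_D(A)=\det(I-S)\,\det\bigl[\ip{(I-S)^{-1}u_z}{u_{z'}}\bigr]_{z,z'\in A}.
\]
This is the Janossy density of $\hat X\cap D$ with respect to $\hl$. Indeed, \eqref{:fred} gives $\EE\prod_{z\in\hat X\cap D}\psi(z)=\det(I-S+T(\psi\hl|_D))$ for bounded $\psi$, and it suffices to expand in $\psi$. The same expansion shows that for $w=\sum_i w_i\delta_{z_i}\in\MM$,
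\begin{equation}\label{:Z}
Z^D(w):=\det(I-S+T(w|_D))=\sum_AJ_D(A)\prod_{z_i\in A}w_i,
\end{equation}
where $A$ runs over the finite sets of atoms of $w|_D$. Differentiating in $w_i$ and using \eqref{:res}, we obtain
\begin{equation}\label{:marg}
\frac1{Z^D(w)}\sum_{A\ni z_i}J_D(A)\prod_{z_j\in A}w_j=w_i\,\kappa_n^D(z_i;w).
\end{equation}

\begin{lem}\label{l:dens}
For measurable $F\ge0$,
\[
\EE F(h^*|_D,\hat X\cap D)=\int\sum_AF(h,A)\,J_D(A)\prod_{z_i\in A}m_i\;Q_D(dh).
\]
In particular, $Q^*_D=Z^DQ_D$.
\end{lem}

\begin{proof}
By the Mecke formula, the terms with $\#A=j$ contribute
\[
\frac1{j!}\int\EE F\Bigl(h|_D+\sum_{i=1}^j m_i\delta_{z_i},\{z_1,\dots,z_j\}\Bigr)J_D(\{z_1,\dots,z_j\})\prod_{i=1}^je^{-m_i}dm_i\,\hl(dz_i).
\]
This is the left-hand side restricted to the event $\#(\hat X\cap D)=j$.
\end{proof}

\begin{prop}\label{p:push}
$Q\circ\Phi^{-1}=Q^*$.
\end{prop}

\begin{proof}
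In Steps 1 and 2, we show that $\Phi^D$ maps $Q_D$ to $Z^DQ_D$. Note that the definitions of $\Phi^D$ and $Z^D$, and parts (1) and (2) of Lemma~\ref{l:kappa}, use only $\|u_x\|\le1$ and \eqref{:bessel} on $\Lambda$.

\emph{Step 1.} Suppose that $u$ takes finitely many values on $\Lambda$. Up to a null set, divide $D$ into finitely many cells $C$ on which $u$ and the layer are constant, with $\lambda_C=\hl(C)>0$. The masses $H_C=h(C)$ have joint density
\[
p(H)=\prod_C\frac{H_C^{\lambda_C-1}e^{-H_C}}{\Gamma(\lambda_C)}
\]
and are independent of the normalized measures $h|_C/H_C$; see \cite{TVY}. The flow fixes these normalized measures and moves $H$ by $\dot H_C=\dot a_t(C)\kappa_CH_C$, where $\kappa_C$ is the value of $\kappa_t^D$ on $C$. Put
\[
Z_t(H)=\det\Bigl(I+\sum_Cb_CP_C\Bigr),\qquad b_C=a_t(C)(H_C-\lambda_C).
\]
Since $P_C$ has rank at most one, $Z_t$ is affine in $b_C$. Hence $\partial Z_t/\partial b_C=Z_t\kappa_C$ does not depend on $H_C$. Also, $\partial_{H_C}(H_Cp)=(\lambda_C-H_C)p$. Therefore
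\begin{align*}
\partial_t(Z_tp)&=\sum_C\dot a_t(C)\,(H_C-\lambda_C)\,Z_t\kappa_C\,p\\
&=-\sum_C\partial_{H_C}\bigl(\dot a_t(C)\kappa_CH_C\,Z_tp\bigr).
\end{align*}
This is the continuity equation of the flow. On each time interval $[l-1,l]$, the vector field is smooth and has bounded logarithmic velocity. By Liouville's theorem, the flow carries $Z_0p=p$ to $Z_np$. Since $Z_n=Z^D$, the claim holds in this case.

\emph{Step 2.} For general $u$, let $u^k$ be its conditional expectations with respect to $\lambda|_\Lambda$, along increasingly finer finite partitions generating the Borel sets of $\Lambda$. By Jensen's inequality, $\|u^k_x\|\le1$ and $u^k$ satisfies \eqref{:bessel} on $\Lambda$. By martingale convergence, $u^k\to u$ a.e., and hence at every atom of $Q_D$-a.e.\ $h$.

For such $h$, the operators in \eqref{:res} and \eqref{:Z} formed with $u^k$ converge in trace norm by dominated convergence. This remains true if $h$ is replaced by $e^{\theta^k}h$ with $\theta^k$ converging boundedly and coordinatewise. By Lemma~\ref{l:ode}, the flows $\Phi^{D,k}(h)$ formed with $u^k$ converge to $\Phi^D(h)$ at each atom, and hence in total variation. The densities $Z^{D,k}$ converge to $Z^D$ a.e. All of them have integral $1$, by Step 1 and Lemma~\ref{l:dens}. By Scheff\'e's lemma they converge in $L^1(Q_D)$, and the claim follows.

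\emph{Step 3.} Fix a window $D=\Lambda\times[n]$, and let $D_k=\Lambda_k\times[n]$ with $\Lambda\subset\Lambda_k\uparrow E$. By Step 2 and Lemma~\ref{l:dens}, $\Phi^{D_k}(h)|_D$ has law $Q_D^*$ for every $k$. By Lemma~\ref{l:kappa}(3) and Lemma~\ref{l:ode}, it converges to $\Phi(h)|_D$ at each atom, and hence in total variation. Thus $\Phi(h)|_D$ has law $Q^*_D$ for every $D$.
\end{proof}

\section{Proof of Theorem \ref{t:split}}\label{s:5}

It remains to separate the atoms of $h^*$ that belong to $\hat X$ from the others. For this we follow the Brownian observation scheme of \cite{OAI}.

Fix windows $D_n=\Lambda_n\times[n]$ increasing to $\hat E$. Write $h^*=\sum_im_i\delta_{z_i}$, listing the atoms in each $D_n\setminus D_{n-1}$ by decreasing mass. Let $\beta_i$ be independent standard Brownian motions, independent of $(h^*,\hat X)$. Put
\[
\sigma_i=1_{\{z_i\in\hat X\}},\qquad Y_i(s)=s\sigma_i+\beta_i(s),\qquad w(s)=\sum_im_ie^{Y_i(s)-s/2}\delta_{z_i}.
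\]
Let $\mathcal F_s$ be generated by $h^*$ and the paths $Y_i$ up to time $s$. For $w=\sum_iw_i\delta_{z_i}$, define
\[
p_i(w)=\limsup_{n\to\infty}w_i\,\kappa_n^{D_n}(z_i;w)
\]
if $w\in\MM$, and $p_i(w)=0$ otherwise. By Lemma~\ref{l:kappa}, $0\le p_i\le1$, and replacing $w$ by $e^\theta w$ changes $p_i$ by a factor of at most $e^{2\|\theta\|_\infty}$. Hence
\begin{equation}\label{:lip}
|p_i(e^\theta w)-p_i(w)|\le2\|\theta\|_\infty .
\end{equation}

\begin{lem}\label{l:post}
For each $s$ and $i$, $p_i(w(s))=\EE[\sigma_i\mid\mathcal F_s]$ a.s.
\end{lem}

\begin{proof}
We have $w(s)\in\MM$ a.s., because $\EE e^{\beta_j(s)-s/2}=1$ and each window contains finitely many points of $\hat X$. Condition on $h^*|_{D_n}$ and on the paths $Y_j|_{[0,s]}$ with $z_j\in D_n$. By Lemma~\ref{l:dens} and the Cameron--Martin formula, the conditional probability of $\hat X\cap D_n=A$ is proportional to
\[
J_{D_n}(A)\prod_{z_j\in A}m_je^{Y_j(s)-s/2}.
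\]
By \eqref{:marg}, the conditional expectation of $\sigma_i$ is $w_i(s)\kappa_n^{D_n}(z_i;w(s))$ for large $n$. The conditioning $\sigma$-fields increase to $\mathcal F_s$, so martingale convergence gives the claim.
\end{proof}

Define
\begin{equation}\label{:W}
W_i(s)=Y_i(s)-\int_0^sp_i(w(r))\,dr .
\end{equation}

\begin{lem}\label{l:W}
The $W_i$ are independent standard Brownian motions, independent of $h^*$. Regard $Y_i$ and $W_i$ as marks of the atom $z_i$. Then $(h^*,Y)\mapsto(h^*,W)$ is an isomorphism of $G$-action systems.
\end{lem}

\begin{proof}
We have $W_i(s)=\beta_i(s)+\int_0^s(\sigma_i-p_i(w(r)))\,dr$. By Lemma~\ref{l:post}, $W_i$ is a continuous $(\mathcal F_s)$-martingale, and $[W_i,W_j]_s=\delta_{ij}s$. L\'evy's characterization gives the first assertion.

Suppose that $(h^*,Y)$ and $(h^*,Y')$ have the same image. Put $\Delta(s)=\sup_i|Y_i(s)-Y'_i(s)|$. By \eqref{:W}, $\Delta(s)\le s$. Then \eqref{:lip} gives $\Delta(s)\le2\int_0^s\Delta(r)\,dr$, so $\Delta=0$. Thus the map is an injective Borel map.

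Each $g\in G$ moves the atoms with their marks, and preserves the joint law of $(h^*,\sigma,Y)$ and each $\mathcal F_s$. By Lemma~\ref{l:post}, the marks $p_i(w(s))$ are therefore a.s.\ equivariant for each $s$. By Fubini's theorem, so are the marks $W_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:split}]
Consider the mark space $\N\times(0,\infty)\times C([0,\infty))$ with the measures
\[
\nu=\sum_l2^{-l}\delta_l\otimes m^{-1}e^{-m}dm\otimes\mathrm{Wiener},\qquad \nu_1=m\,\nu .
\]
Both are nonatomic, $\nu$ is $\sigma$-finite and infinite, and $\nu_1$ is a probability measure. Modulo null sets, they are isomorphic to Lebesgue measure on $\R_+$ and on $[0,1]$. So we may use them as the mark distributions in the theorem.

With this choice, the atoms of $h^*$ with $\sigma_i=1$, marked by layer, mass and $\beta_i$, form $X^\sharp$. The other atoms form $\Pi$. Since $\sigma_i=\lim_{s\to\infty}Y_i(s)/s$, the systems $(X^\sharp,\Pi)$ and $(h^*,Y)$ are isomorphic. By Lemmas~\ref{l:W} and \ref{l:phi} and Proposition~\ref{p:push}, the maps
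\[
(h^*,Y)\longmapsto(h^*,W)\longmapsto(\Phi^{-1}(h^*),W)
\]
are isomorphisms. The last system is a gamma random measure with independent Brownian marks, that is, a Poisson point process with intensity $\lambda\otimes\nu$. None of these maps changes the locations.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:6}

In this section, $G$, $E$, $\lambda$ and $k$ are as in Theorem~\ref{t:main}. We say that an invariant point process $X$ with intensity measure $\lambda$ \emph{splits} if the conclusion of Theorem~\ref{t:split} holds for it. Let $\Xi$ be a Poisson point process on $G\times[0,1]$, independent of $N$, whose intensity is the product of left Haar measure and Lebesgue measure. We shall prove the following.

\begin{prop}\label{p:abs}
If $X$ splits, then $X$ is isomorphic to $(N,\Xi)$.
\end{prop}

Assume that $X$ splits, and regard $X$ as a function of $N$. The system $N$ is mixing, because a compact subset of $E$ is disjoint from its translates by all $g$ outside a compact subset of $G$. Hence $X$ is ergodic, and a.s.\ nonempty. It is a.s.\ infinite, since otherwise a uniformly chosen point of $X$ would give a finite nonzero invariant measure on $E$. This is impossible for a proper action of a noncompact group.

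A proper action has a Borel transversal. Hence there is a Borel map $c$ from the $k$-tuples with trivial stabilizer to $G$ such that $c(g\mathbf x)=g\,c(\mathbf x)$. By \eqref{:free}, $c$ is a.s.\ defined on all $k$-tuples of distinct locations of $N$. For a $(k+1)$-tuple $\tau$, we write $c(\tau)$ for the value of $c$ on the first $k$ entries, and call it the \emph{frame} of $\tau$. We call the last entry the \emph{carrier} of $\tau$.

\begin{lem}\label{l:pack}
There is an equivariant Borel rule that a.s.\ selects a nonempty family $\Pk=\Pk(X)$ of pairwise disjoint $(k+1)$-tuples of distinct points of $X$, and gives them distinct invariant real names. Only finitely many $\tau\in\Pk$ have $c(\tau)$ in a given compact set.
\end{lem}

\begin{proof}
We first show that $X$ a.s.\ has trivial stabilizer. Since $\lambda$ is nonatomic, the Mecke formula shows that a.s.\ there are no $k$-tuples $\mathbf x,\mathbf x'$ of locations of $N$ and two further distinct locations $y,y'$ with $y'=c(\mathbf x')c(\mathbf x)^{-1}y$. Suppose that $gX=X$. Take a $k$-tuple $\mathbf x$ of distinct points of $X$ and put $\mathbf x'=g\mathbf x$. Then $g=c(\mathbf x')c(\mathbf x)^{-1}$, so $g$ fixes all but finitely many points of $X$. Hence $g$ fixes a $k$-tuple of distinct points of $X$, and $g$ is the identity.

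Define the name of a $(k+1)$-tuple $\tau$ as the image of $c(\tau)^{-1}(X,\tau)$ under a fixed Borel injection into $\R$. By the previous paragraph, distinct tuples have distinct names.

Call $\tau$ admissible if $c(\tau)^{-1}\tau\in L^{k+1}$, where the compact set $L\subset E$ is so large that admissible tuples exist with positive probability. Only finitely many admissible tuples have their frame in a given compact set. By properness, each admissible tuple therefore meets only finitely many others. For a rational interval $R$, select the admissible tuples that have their name in $R$ and meet no other such tuple. Every admissible tuple is selected for some $R$. So for some fixed $R$, the selected family is nonempty with positive probability, and hence a.s.\ by ergodicity.
\end{proof}

We need an allocation rule. Suppose that we are given a nonempty family of elements $c_a\in G$ with distinct real names, of which finitely many lie in each compact set. Let $T$ be $E$ or $G$, with a fixed exhaustion by compact sets $T_j$. For $t\in T$, take the least $j$ such that $c_a^{-1}t\in T_j$ for some $a$. By properness there are finitely many such $a$, and we allocate $t$ to the one with the least name. This rule is Borel and equivariant.

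Let $\mathsf Z$ be the system consisting of $X$ and independent uniform labels $\omega_\tau\in[0,1]$, $\tau\in\Pk$. For $r\ge0$, let $\mathsf W_r$ be the system consisting of $(N,\Xi)$ and independent uniform labels in $\{0,1\}^r$ on the points of $N$. We write $\ell_\tau$ for the label of the carrier of $\tau$.

\begin{lem}\label{l:ZW}
For each $r\ge0$, there is an isomorphism from $\mathsf W_r$ to $\mathsf Z$ that preserves $X$ and under which $\ell_\tau$ consists of the first $r$ binary digits of $\omega_\tau$, for all $\tau\in\Pk$.
\end{lem}

\begin{proof}
Because the splitting preserves locations, $\mathsf W_r$ is isomorphic to $(X^\sharp,\Pi,\Xi)$ with independent labels on the points of $X$ and $\Pi$. Allocate $E$ and $G$ to the tuples in $\Pk$ using their frames, except that the points of each $\tau$ are allocated to $\tau$ itself. Let $V_\tau$ record, after translation by $c(\tau)^{-1}$, all the data in the regions allocated to $\tau$ other than $\ell_\tau$.

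Given $X$, the variables $V_\tau$ and $\ell_\tau$, $\tau\in\Pk$, are independent. The conditional law of $V_\tau$ is a Borel function of $c(\tau)^{-1}(X,\tau)$. It is nonatomic, because $V_\tau$ includes the uniform marks of the points of $\tau$. Let the binary expansion of $\omega_\tau$ be $\ell_\tau$ followed by the expansion of the quantile transform of $V_\tau$. This defines the required isomorphism.
\end{proof}

The next lemma moves the labels into the positions of the carriers.

\begin{lem}\label{l:swap}
For each $r\ge1$, there are automorphisms $\alpha_n$ of $\mathsf W_r$ with the following properties.

\noindent{\rm(1)} $f\circ\alpha_n\to f$ in $L^2$ for every $f\in L^2(\sigma[N,\Xi])$.

\noindent{\rm(2)} For every $f'\in L^2(\sigma[X,(\ell_\tau)_{\tau\in\Pk}])$, there are $f_n\in L^2(\sigma[X])$ with $f_n\circ\alpha_n\to f'$ in $L^2$.
\end{lem}

\begin{proof}
\emph{Step 1: coarse information.} Fix increasingly finer countable Borel partitions $\mathcal B_n$ of $E$ into relatively compact sets that together separate points. Allocate $E$ to the points $(b,s)$ of $\Xi$, using $s$ as the name. Subdivide the region of $(b,s)$ by the sets $bB$, $B\in\mathcal B_n$. We call the pieces $n$-cells.

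Let $\GG_n$ be generated by $\Xi$ and by the set of pairs (the $n$-cell containing $x$, $s$) for $(x,s)\in N$. These $\sigma$-fields are invariant and increase to $\sigma[N,\Xi]$. Enumerate the points of $N$ in a $\GG_1$-measurable way, and regard tuples of points as tuples of indices. Given $\GG_n$, the locations are independent, and a point in the $n$-cell $C$ has law $\lambda(\,\cdot\mid C)$. Put
\[
\Pk_n=\{\tau:\PP(\tau\in\Pk\mid\GG_n)>1/2\}.
\]
This family is $\GG_n$-measurable. It is equivariant because $\GG_n$ is invariant. Its members are pairwise disjoint, since two distinct overlapping tuples cannot both lie in $\Pk$. By martingale convergence,
\begin{equation}\label{:Pn}
1_{\{\tau\in\Pk_n\}}\to1_{\{\tau\in\Pk\}}\quad\text{a.s.\ for each }\tau.
\end{equation}

\emph{Step 2: the automorphisms.} Let $\chi:E\to[0,1]$ be the quantile transform for a probability measure equivalent to $\lambda$. Let $d_m(x)\in\{0,1\}^r$ be the binary digits of $\chi(x)$ in places $m+1,\dots,m+r$. Under any probability measure $\rho\ll\lambda$, $\chi$ has a density. Approximating it by dyadic step functions, we see that
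\begin{equation}\label{:hash}
\rho\circ d_m^{-1}\text{ converges to the uniform distribution as }m\to\infty.
\end{equation}

Fix $n$ and $m$, and a Borel injection $\iota:E\to\R$. For $\tau\in\Pk_n$, let $y_\tau$ be the location of its carrier and $C_\tau$ the $n$-cell containing it. Order $C_\tau$ lexicographically by
\[
\bigl(d_m(c(\tau)^{-1}y),\ \iota(c(\tau)^{-1}y)\bigr).
\]
Let $U_\tau$ be the quantile transform of $y_\tau$ for this order and the law $\lambda(\,\cdot\mid C_\tau)$.

Condition on $\GG_n$ and on the locations and labels of all points that are not carriers of tuples in $\Pk_n$. By disjointness, this fixes the frames of these tuples. The pairs $(U_\tau,\ell_\tau)$, $\tau\in\Pk_n$, are then independent and uniform, and they determine the remaining data. For all $\tau\in\Pk_n$, exchange $\ell_\tau$ with the first $r$ digits of $U_\tau$, and move the carrier to the point of $C_\tau$ given by the new value of $U_\tau$. This defines a measure-preserving involution $\alpha_{n,m}$. It commutes with $G$ and fixes every $\GG_n$-measurable function.

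The level sets of $d_m(c(\tau)^{-1}\,\cdot\,)$ in $C_\tau$ correspond to consecutive intervals of values of $U_\tau$. By \eqref{:hash} and the invariance of $\lambda$, their lengths tend to $2^{-r}$. Hence, for fixed $n$ and $\tau$, the probability that $\tau\in\Pk_n$ and that $d_m(c(\tau)^{-1}y_\tau)$ differs from the first $r$ digits of $U_\tau$ tends to $0$ as $m\to\infty$. Choose $m(n)$ so that this probability is at most $1/n$ for the first $n$ tuples in a fixed list of all index tuples. Put $\alpha_n=\alpha_{n,m(n)}$.

For any $\tau$, let $y_\tau$ again be the location of its carrier, and put $\ell^n_\tau=d_{m(n)}(c(\tau)^{-1}y_\tau)$. Since $\alpha_n$ preserves the measure and exchanges the digits with the labels, \eqref{:Pn} gives
\begin{equation}\label{:dec}
\PP\bigl(\tau\in\Pk,\ \ell^n_\tau\circ\alpha_n\ne\ell_\tau\bigr)\to0\quad\text{for each }\tau.
\end{equation}

\emph{Step 3: verification.} For $f\in L^2(\sigma[N,\Xi])$, we have
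\[
\|f\circ\alpha_n-f\|\le2\|f-\EE[f\mid\GG_n]\|\to0 .
\]
This proves (1).

Let $\mathcal S$ consist of the events $A$ for which there are $A_n\in\sigma[X]$ with $\PP(A\,\triangle\,\alpha_n^{-1}A_n)\to0$. This class is closed under Boolean operations and limits in measure, so it is a $\sigma$-field. By (1), it contains $\sigma[X]$.

Fix a relatively compact Borel set $R\subset E^{k+1}$ and $j\in\{0,1\}^r$. Let $I_\tau$ indicate that $\tau\in\Pk$ and that its locations lie in $R$. As the tuples in $\Pk$ are disjoint, $\sum_\tau\EE I_\tau<\infty$. Put
\[
M=\sum_\tau I_\tau1_{\{\ell_\tau=j\}},\qquad M_n=\sum_\tau I_\tau1_{\{\ell^n_\tau=j\}}.
\]
Then $M_n$ is a function of $X$, and
\[
\EE|M-M_n\circ\alpha_n|\le\sum_\tau\Bigl(\EE|I_\tau-I_\tau\circ\alpha_n|+\EE\bigl[I_\tau1_{\{\ell^n_\tau\circ\alpha_n\ne\ell_\tau\}}\bigr]\Bigr).
\]
Each summand is at most $3\EE I_\tau$ and tends to $0$ by (1) and \eqref{:dec}. So the sum tends to $0$, and $M$ is $\mathcal S$-measurable. Together with $X$, the variables $M$ generate $\sigma[X,(\ell_\tau)_{\tau\in\Pk}]$. Approximation by simple functions gives (2).
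\end{proof}

\begin{proof}[Proof of Proposition \ref{p:abs}]
We apply Lemma~\ref{l:int} to $\mathsf Z$ with $\mathcal A=\sigma[X]$. Let $F$, $F'$ and $\epsilon$ be given. Choose $r$ so that every element of $F'$ is within $\epsilon/2$ of a function of $X$ and the first $r$ digits of the labels. Identify $\mathsf Z$ with $\mathsf W_r$ by Lemma~\ref{l:ZW}. By Lemma~\ref{l:swap}, $\alpha_n$ has the required properties for large $n$. Hence $X$ is isomorphic to $\mathsf Z$. By Lemma~\ref{l:ZW} with $r=0$, $\mathsf Z$ is isomorphic to $(N,\Xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Theorem~\ref{t:split}, $\mu$ splits. The process $\pi_{r\lambda}$ also splits, with $r\lambda$ in place of $\lambda$: divide the points of $N$ according to whether the second coordinate is less than $1$, and subtract $1$ from it when it is not. The processes $N$ for $\lambda$ and for $r\lambda$ are isomorphic by scaling the second coordinate. By Proposition~\ref{p:abs}, both $\mu$ and $\pi_{r\lambda}$ are isomorphic to $(N,\Xi)$.
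\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
In case (1), $\lambda$ is a left Haar measure. It is nonatomic, and \eqref{:free} holds with $k=1$.

In case (2), the action is proper. Let $d=\dim E$. For each $x$ and a.e.\ $(y_1,\dots,y_d)$, the $y_j$ lie outside the cut locus of $x$, and the initial vectors of the minimal geodesics from $x$ to the $y_j$ span $T_xE$. An isometry fixing $x,y_1,\dots,y_d$ then has identity differential at $x$, so it is the identity. Thus \eqref{:free} holds with $k=d+1$.
\end{proof}

\section{Proof of Theorem \ref{t:fin}}\label{s:7}

In this section, $N$ is a Poisson point process on $\R^d\times F$ with intensity $\mathrm{Leb}\otimes\nu$, where $\nu$ is $\sigma$-finite. Put $C=[0,1)^d$. A factor $X=\phi(N)$ is \emph{finitary} if there are events $A_r$ and random configurations $\eta_r$, $r\in\N$, both determined by the restriction of $N$ to $[-r,r]^d\times F$, such that
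\[
X\cap C=\eta_r\ \text{ a.s.\ on }A_r,\qquad \PP\Bigl(\bigcup_rA_r\Bigr)=1 .
\]
We show that this forces a lower bound on correlations along an arithmetic progression. Frequency sets that avoid the rationals were used for a related purpose by Bownik and Speegle \cite{BS}.

\begin{proof}[Proof of Theorem \ref{t:fin}]
Suppose that $X$ is a finitary factor of $N$. Let $\eta$ equal $\eta_r$ on $A_r$ and be empty otherwise, where $r$ is chosen so that $\eta$ is nonempty with positive probability. Since $\eta\subset X$ a.s., the intensity measure of $\eta$ has a density $f$, which is not a.e.\ zero.

Put $q=2r+1$ and $v=(q,0,\dots,0)$. Apply the rule defining $\eta$ around each of $v,2v,\dots,nv$. The resulting configurations are independent and are a.s.\ contained in $X$. Hence the $n$-point correlation function of $X$ satisfies
\[
\det[K(x_a+av,x_b+bv)]_{a,b=1}^n\ge\prod_{a=1}^nf(x_a)\quad\text{for a.e.\ }(x_1,\dots,x_n)\in C^n.
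\]
Choose $\delta>0$ and $x_0$ such that every neighborhood of $x_0$ meets $\{f\ge\delta\}$ in positive measure. Let all $x_a$ tend to $x_0$ within this set. Since $K$ is continuous and translation-invariant,
\begin{equation}\label{:toep}
\det[K((a-b)v,0)]_{a,b=1}^n\ge\delta^n\quad\text{for all }n.
\end{equation}

On the other hand, for $l\in\Z$,
\[
K(lv,0)=\int_0^1e^{2\pi ils}\psi(s)\,ds,\qquad\psi(s)=q^{-1}\#\{t\in A:qt-s\in\Z\}.
\]
The compact set $qA$ is disjoint from $\Z$, so $\psi$ vanishes on an interval. Szeg\H{o}'s theorem \cite{GS} states that, for bounded $\psi\ge0$, the $n$th root of the Toeplitz determinant in \eqref{:toep} converges to $\exp\int_0^1\log\psi(s)\,ds$. Here this limit is $0$, which contradicts \eqref{:toep}.
\end{proof}

\end{document}
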